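\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Solvmanifolds quasi-isometric to finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
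We show that a homogeneous Einstein manifold of negative scalar curvature is quasi-isometric to a finitely generated group only if it is a symmetric space, and that a homogeneous Hadamard manifold is so only if it is bi-Lipschitz to one. Both facts follow from a theorem on solvable Lie groups having an element which expands the commutator subalgebra. Such a group is quasi-isometric to a finitely generated group exactly when it carries a symmetric left-invariant metric. This is the large-scale form of the theorems of Heintze and Jablonski on compact quotients.

The proof rests on a study of the quasi-isometries of these groups, in every rank. They act on a complex at infinity. Either they all fix a face of this complex, or the complex is a spherical building and the group is a product of a Euclidean group, Iwasawa groups and Heintze groups.
\end{abstract}

\maketitle

\section{Introduction}

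\subsection{Rigidity of existence of compact quotients}

Every symmetric space of non-compact type covers a compact manifold \cite{Borel}. Other homogeneous spaces of a similar kind do not. Heintze \cite{Heintze} proved that a homogeneous space of negative curvature with a compact quotient is symmetric; see \cite{AW1,AW2} for non-positive curvature and \cite{AC} for a class containing the homogeneous quaternionic K\"ahler solvmanifolds. In \cite[Theorem 1.13]{Jab}, Jablonski replaced the curvature hypotheses by an algebraic one. Call a solvable Lie group \emph{positive} if, for some $X$ in its Lie algebra, the eigenvalues of $\ad X$ on the nilradical have positive real part. His theorem says that a left-invariant metric on a simply-connected, positive, almost completely solvable group has a quotient of finite volume only if it is symmetric. With the Alekseevskii conjecture, now a theorem of B\"ohm and Lafuente \cite{BL}, it follows that compact, locally homogeneous Einstein manifolds of negative scalar curvature are locally symmetric.

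These results are obtained by analyzing the isometry group, which is a Lie group. They leave open whether a non-symmetric space could be the large-scale model of a compact manifold which is not locally homogeneous.

\begin{question}\label{q:main}
Which homogeneous Einstein manifolds, and which homogeneous Hadamard manifolds, are quasi-isometric to a finitely generated group?
\end{question}

Such a group acts on the space only by quasi-isometries. These can form an infinite-dimensional group, so Levi decompositions are not available. We answer the question for the following class of groups. It contains the positive groups and their products with $\R^m$.

\begin{defin}
A solvable Lie algebra $\fs$ is weakly positive if, for some $H\in\fs$, all eigenvalues of $\ad H$ on $[\fs,\fs]$ have positive real part. We use the same term for a Lie group with this Lie algebra.
\end{defin}

By an \emph{Iwasawa group} we mean the subgroup $AN$ of a semi-simple group $KAN$ of non-compact type. The trivial group is allowed.

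\begin{thm}\label{thm:main}
Let $S$ be a simply-connected, weakly positive, solvable Lie group. The following are equivalent.
\begin{enumerate}
\item Some left-invariant metric on $S$ has a compact quotient.
\item $S$ is quasi-isometric to a finitely generated group.
\item $S$ is quasi-isometric to a unimodular, compactly generated, locally compact group.
\item Some left-invariant metric on $S$ is symmetric.
\end{enumerate}
If $S$ is completely solvable, these hold if and only if $S$ is the direct product of some $\R^m$ and an Iwasawa group.
\end{thm}

The content of the theorem is the implication from (iii) to (iv). It answers Question \ref{q:main} completely.

\begin{cor}\label{cor:einstein}
A homogeneous Einstein manifold of negative scalar curvature is quasi-isometric to a finitely generated group if and only if it is a symmetric space.
\end{cor}

This applies, for example, to the Bergman metric of a bounded homogeneous domain. There it is a large-scale version of Hano's theorem \cite{Hano}.

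\begin{cor}\label{cor:hadamard}
A simply-connected homogeneous manifold $M$ of non-positive curvature is quasi-isometric to a finitely generated group if and only if some transitive group of isometries of $M$ preserves a symmetric metric. In that case $M$ is bi-Lipschitz to a symmetric space.
\end{cor}

The groups quasi-isometric to symmetric spaces are known \cite{KL01}, so we obtain a description of all the groups that occur.

\begin{cor}\label{cor:groups}
Let $\Gamma$ be a finitely generated group quasi-isometric to a simply-connected, weakly positive, solvable Lie group. Then $\Gamma$ has a finitely generated, virtually abelian, normal subgroup whose quotient is trivial or a cocompact lattice in the isometry group of a symmetric space of non-compact type.
\end{cor}

\subsection{Quasi-isometries of solvable Lie groups}

After a standard modification we may assume that $S$ is completely solvable. Then $S=N\rtimes A$, where $N=[S,S]$ and $A\simeq\R^k$. We call $k$ the rank and the cosets $xA$, $x\in N$, the \emph{flats}. The completely solvable, weakly positive groups of rank one with $N\neq\{e\}$ are the (purely real) \emph{Heintze groups}.

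\begin{thm}\label{thm:flats-intro}
Let $S$ be simply-connected, completely solvable and weakly positive, of rank $k$. The image of a quasi-isometric embedding $\R^k\to S$ lies within distance $D$ of finitely many flats, where $D$ depends only on $S$ and on the constants of the embedding.
\end{thm}

The roots of $A$ on $\fn$ cut $A$ into chambers. One of them, $C_0$, is the set where all roots are positive. Gluing the chambers of all flats along their asymptotic faces gives a complex $\Delta$, which is the Tits building when $S$ is an Iwasawa group. Theorem \ref{thm:flats-intro} yields an action of the quasi-isometries of $S$ on $\Delta$. This action takes over the role that the isometry group plays in \cite{Jab}.

\begin{thm}\label{thm:dichotomy}
Let $S$ be simply-connected, completely solvable, weakly positive and non-abelian. At least one of the following holds.
\begin{enumerate}
\item There is a non-trivial face of $C_0$ which is fixed by every quasi-isometry of $S$.
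\item $S$ is a direct product of some $\R^m$, of Iwasawa subgroups of simple Lie groups of real rank at least two, and of Heintze groups.
\end{enumerate}
\end{thm}

In particular, (i) holds for every indecomposable $S$ of rank at least two which is not an Iwasawa group. This is the analogue in higher rank of the pointed sphere conjecture for Heintze groups \cite{Cornulier}.

We outline the proofs. Pushing a quasi-flat in the direction $H$ makes it closed to exponential accuracy, and this produces the flats in Theorem \ref{thm:flats-intro}. Next, each wall of $C_0$ across which $C_0$ can be moved by a quasi-isometry gives a reflection. If some wall has no reflection, we find a fixed face. If every wall has one, we show that $\Delta$ is a compact Moufang building and apply the classification of Burns and Spatzier \cite{BS}. Finally, a fixed face gives a direction in which volume contracts and which all quasi-isometries respect. A counting argument shows that this cannot happen in a unimodular group.

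\subsection{Earlier work}

For Heintze groups, Theorem \ref{thm:main} follows from the work of Carrasco Piaggio \cite{CP} and of Dymarz, Fisher and Xie \cite{DFX}, together with \cite{CCMT}; compare \cite{GSWW}. We use \cite{CP,DFX}, and the splitting theorem of Kapovich, Kleiner and Leeb \cite{KKL}, to treat factors of rank one. In higher rank, the quasi-isometries of symmetric spaces were determined by Kleiner and Leeb \cite{KL97} and by Eskin and Farb \cite{EF}, and some non-symmetric groups are distinguished from one another in \cite{GP}. We know of no published answer to Question \ref{q:main} for irreducible, non-symmetric spaces of higher rank.

Passing from quasi-flats to a complex at infinity is the strategy of \cite{Mostow,KL97,EF}, where the complex is known in advance to be a building. For symmetric spaces, Theorem \ref{thm:flats-intro} is proved in \cite{KL97,EF}. The use of top-dimensional cycles is close in spirit to \cite{KlLa}; see also \cite{Isl} for the filling of such cycles in homogeneous Hadamard manifolds. The final count is an instance of the mass transport principle \cite{BLPS}.

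\begin{remark}
We do not treat solvable groups which fail to be weakly positive, such as $Sol$. For groups of that kind, see \cite{EFW} and the recent solution \cite{OAI} of the recognition problem for polycyclic groups.
\end{remark}

\subsection{Organization of the paper}
Sections \ref{sec:prereq} and \ref{sec:quoted} contain the prerequisites and the results we quote. Quasi-flats are studied in Section \ref{sec:flats} and the complex $\Delta$ in Section \ref{sec:complex}. Theorems \ref{thm:dichotomy} and \ref{thm:main} are proved in Sections \ref{sec:building} and \ref{sec:main}, respectively, and the corollaries in Section \ref{sec:appl}.

\section{Prerequisites for weakly positive groups}\label{sec:prereq}

\subsection{Reduction to real eigenvalues}
Let $\fs$ be weakly positive, with $H$ as in the definition, and put $\fn=[\fs,\fs]$. The map $\ad H$ sends $\fs$ into $\fn$ and is invertible on $\fn$. Hence $\fa=\ker\ad H$ is a subalgebra complementary to $\fn$, and it is abelian because $[\fa,\fa]\subset\fa\cap\fn$. The simply-connected group is $N\rtimes A$. We identify $A$ with $\fa$ and write it additively. The next lemma is a modification in the sense of \cite{GW}.

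\begin{lemma}\label{lem:shadow}
Let $R$ be simply-connected and weakly positive. There are a completely solvable, weakly positive group $S=N\rtimes A$ and a compact group $T$ of automorphisms of $S$, fixing $A$ pointwise, with the following property. The group $R$ acts simply-transitively on $S$, and preserves every left-invariant metric which is $T$-invariant.
\end{lemma}

\begin{proof}
Write $R=N\rtimes A$. For $a\in\fa$, let $\epsilon(a)$ act on the generalized weight space of weight $\lambda$ in $\fn\otimes\mathbb C$ as the scalar $i\,\mathrm{Im}\,\lambda(a)$. These are derivations of $\fn$ which commute with each other and with $\ad\fa$. Let $S$ be the semi-direct product defined by $a\mapsto\ad a-\epsilon(a)$, and let $T$ be the closure of $\exp\epsilon(\fa)$. Then $xa\mapsto(xa,\exp\epsilon(a))$ embeds $R$ in $S\rtimes T$ as a subgroup acting simply-transitively on $S$.
\end{proof}

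Until the end of Section \ref{sec:cs}, $S=N\rtimes A$ is completely solvable, weakly positive and non-abelian, and $k=\dim A$. We have the decomposition $\fn=\bigoplus\fn_\alpha$ into generalized weight spaces of $\fa$. The \emph{roots} $\alpha\in\fa^*$ are all positive on $H$, and $[\fn_\alpha,\fn_\beta]\subset\fn_{\alpha+\beta}$. For $x\in N$ and $a\in A$ we write $x^a=a^{-1}xa$, so that $\log x^a=e^{-\ad a}\log x$.

\subsection{The metric}
Rescale $H$ so that $\alpha(H)>1$ for every root. We can then choose a left-invariant metric with $\fa\perp\fn$ and $\|e^{-t\ad H}|_\fn\|\le e^{-t}$ for $t\ge0$. Write each $s\in S$ as $s=\nu(s)h(s)$, with $\nu(s)\in N$ and $h(s)\in A$. The \emph{height} $h$ is a $1$-Lipschitz homomorphism, and the flats are isometrically embedded. At a point of height $a$, the differential of $\nu$ has norm $\|\Ad(a)|_\fn\|$.

Let $r_t$ be right translation by $\exp tH$. In the left-invariant frame its differential is the identity on $\fa$ and $e^{-t\ad H}$ on $\fn$. Hence, for $t\ge0$, pulling back by $r_t$ multiplies the norm of a $(k+1)$-form by at most $e^{-t}$.

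Put $\|x\|=|\log x|$ for $x\in N$. Up to multiplicative and additive constants,
\begin{equation}\label{eq:dist}
d(xa,x'a')\asymp|a-a'|+\log\big(1+\|(x^{-1}x')^a\|\big).
\end{equation}
The upper bound comes from writing $y=\exp(tH)\,y^{tH}\exp(-tH)$. For the lower bound, note that along a path of length $\ell$ starting at $e$, the coordinate $\nu$ moves with speed at most exponential in $\ell$.

\subsection{Quasi-isometries}
An \emph{$L$-embedding} is an $L$-Lipschitz map $f$ with $d(f(p),f(q))\ge d(p,q)/L-L$. It is an \emph{$L$-quasi-isometry} if its image is $L$-dense. As $S$ is homogeneous and diffeomorphic to a Euclidean space, every quasi-isometric embedding of $\R^k$ or $S$ into $S$ is at bounded distance from an $L$-embedding. Both $L$ and the distance depend only on the original constants. So we work with Lipschitz maps throughout.

Let $\cQ_L$ be the set of $L$-quasi-isometries $f:S\to S$ with $d(e,f(e))\le L$. It is compact and metrizable for locally uniform convergence. For some $L'$, composition is a continuous map $\cQ_L\times\cQ_L\to\cQ_{L'}$, and each $f\in\cQ_L$ has a quasi-inverse in $\cQ_{L'}$ with error at most $L'$. The letter $c$ denotes positive constants which depend only on $S$ and $L$, and which may change from line to line.

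\section{Prerequisites for rigidity}\label{sec:quoted}

Here we state the results that enter the proofs of the theorems. The first is the completely solvable case of \cite[Theorem 1.13]{Jab}. Its last assertion holds because isometric completely solvable groups are isomorphic \cite{GW}.

\begin{thm}[Jablonski]\label{thm:jab}
Let $S$ be simply-connected, completely solvable and positive. If the isometry group of a left-invariant metric on $S$ is unimodular, then the metric is symmetric, and $S$ is an Iwasawa group.
\end{thm}

\begin{thm}[Gordon--Jablonski \cite{GJ}]\label{thm:GJ}
Let $g$ be a left-invariant Einstein metric of negative scalar curvature on a solvable Lie group. The isometry group of any left-invariant metric is contained in that of $\varphi^*g$, for some automorphism $\varphi$.
\end{thm}

For spherical buildings we follow \cite{Tits}; in particular, buildings are thick. A spherical building is a \emph{compact metric building} if its vertex set has a compact metrizable topology in which the simplices of each type, viewed as tuples of vertices, form a closed set. It is \emph{topologically Moufang} if the following holds for every half-apartment. The continuous automorphisms which fix all chambers having a panel in the interior of the half-apartment act transitively on the apartments containing it.

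\begin{thm}[Burns--Spatzier \cite{BS}]\label{thm:BS}
Let $\Delta$ be an infinite, irreducible, topologically Moufang, compact metric building of rank at least two, whose space of chambers is locally connected. Then the identity component $G$ of its group of continuous automorphisms is a non-compact simple Lie group, and $\Delta$ is the building of parabolic subgroups of $G$.
\end{thm}

The following is a special case of \cite[Theorem B]{KKL}.

\begin{thm}[Kapovich--Kleiner--Leeb]\label{thm:KKL}
Let $X=\R^m\times X_1\times\dots\times X_p$, where each $X_i$ is a Heintze group or an irreducible symmetric space of non-compact type and rank at least two. For each $L$-quasi-isometry $f$ of $X$ there are a permutation $\sigma$ and quasi-isometries $f_i:X_i\to X_{\sigma(i)}$ such that $\mathrm{pr}_{\sigma(i)}\circ f$ is at bounded distance from $f_i\circ\mathrm{pr}_i$. All constants depend only on $X$ and $L$.
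\end{thm}

A Heintze group is Gromov hyperbolic, and all the rays $t\mapsto s\exp tH$ converge to one boundary point $\infty$. The group is of \emph{Carnot type} if $\ad H$ is diagonalizable and its lowest eigenspace in $\fn$ generates $\fn$.

\begin{thm}\label{thm:rank1}
Let $S$ be a Heintze group.
\begin{enumerate}
\item (Carrasco Piaggio \cite{CP}.) If $S$ is not of Carnot type, every quasi-isometry of $S$ fixes $\infty$.
\item (Dymarz--Fisher--Xie \cite[Corollary 1.2]{DFX}.) If $S$ is of Carnot type and $\dim N\ge2$, every cobounded quasi-action of a group on $S$ is quasi-conjugate to an action by isometries of some left-invariant Riemannian metric.
\end{enumerate}
\end{thm}

\section{Quasi-flats}\label{sec:flats}

We prove the following more precise form of Theorem \ref{thm:flats-intro}.

\begin{thm}\label{thm:flats}
For each $L$ there is a constant $D$ with the following property. For every $L$-embedding $q:\R^k\to S$ there is a finite, non-empty set $E\subset N$ such that
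\begin{enumerate}
\item $q(\R^k)$ lies within distance $D$ of $EA$, and
\item for each $x\in E$, the ray $x\exp(-tH)$, $t\ge0$, stays at bounded distance from $q(\R^k)$.
\end{enumerate}
\end{thm}

For a smooth, compactly supported $k$-form $\Omega$ on $S$, put $I(\Omega)=\int_{\R^k}q^*\Omega$. The preimage under $q$ of a ball of radius $R$ has measure at most $c(1+R)^k$.

\begin{lemma}\label{lem:limit}
The limit $I_\infty(\Omega)=\lim_{t\to\infty}I(r_t^*\Omega)$ exists. If $\Omega$ is supported in a ball of radius $R$, then for $t\ge0$
\begin{equation}\label{eq:limit}
|I(r_t^*\Omega)-I_\infty(\Omega)|\le c\,e^{-t}(1+R+t)^k\sup|d\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
The flow $r_t$ is generated by the left-invariant field $H$. By the formulas of Cartan and Stokes, $\frac{d}{dt}I(r_t^*\Omega)=I(\iota_H\,r_t^*d\Omega)$. The form on the right has norm at most $c\,e^{-t}\sup|d\Omega|$ and is supported in a ball of radius $R+ct$. Now integrate from $t$ to $\infty$.
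\end{proof}

\begin{lemma}\label{lem:atoms}
There are a finite set $E\subset N$ and non-zero integers $n_x$, $x\in E$, such that
$$I_\infty(\Omega)=\sum_{x\in E}n_x\int_{xA}\Omega\qquad\text{for all }\Omega .$$
\end{lemma}

\begin{proof}
Let $da$ denote the volume form of $A$ and also its pull-back by $h$. Write $\Omega=u\,da+\Omega'$, where $\Omega'$ vanishes on the flats. Then $r_t^*\Omega'$ is exponentially small, so we may assume that $\Omega=u\,da$.

Choose $\theta>0$ so small that $\|\Ad(a)|_\fn\|\le e^{-t/2}$ on the ball $B_t=\{a\in A:|a+tH|<\theta t\}$. Let $K\subset N$ be a closed ball, and let $K'$ be its $1$-neighborhood in $N$. For large $t$, the set
$$Z_t=\{z\in\R^k: h(q(z))\in B_t,\ \nu(q(z))\in K'\}$$
lies in the ball of radius $ct$ about $0$. Here $c$ does not depend on $K$.

Thus $Z_t$ meets at most $ct^k$ cubes of the unit grid. On each of them, $\nu\circ q$ oscillates by at most $c\,e^{-t/2}$. So on any connected subset of $Z_t$ it oscillates by at most $\epsilon_t=c\,t^ke^{-t/2}$.

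Consider the components $W$ of the open set $(h\circ q)^{-1}(B_t)$ which contain a point whose image $x_W$ under $\nu\circ q$ lies in $K$. Once $\epsilon_t<1$, a path in $W$ starting at that point cannot leave $Z_t$. Hence $W\subset Z_t$. In particular $W$ is bounded, so $h\circ q:W\to B_t$ is proper and has a degree $n_W$. We have
$$\sum_W|n_W|\vol(B_t)\le\int_{Z_t}|\mathrm{Jac}(h\circ q)|\le ct^k ,$$
and therefore $\sum_W|n_W|\le c$.

Suppose that $\nu(\mathrm{supp}\,u)\subset K$. For large $t$, the support of $u\circ r_t$ has heights in $B_t$. Replacing $\nu\circ q$ by the constant $x_W$ on each $W$, we get
$$I(r_t^*\Omega)=\sum_W n_W\int_Au(x_Wa)\,da+O(\epsilon_tt^k).$$
Along a sequence $t\to\infty$, the measures $\sum n_W\delta_{x_W}$ converge to an integral combination of at most $c$ Dirac masses. This proves the formula for forms supported over $K$. As $K$ is arbitrary and $c$ does not depend on it, the lemma follows.
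\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flats}]
Take $E$ from the lemma. There is a smooth map $g:S\to\R^k$ with $|dg|\le c$ and $|g(q(z))-z|\le c$ for all $z$. To construct it, invert $q$ on a sufficiently sparse net, extend each coordinate as a Lipschitz function, and smooth.

Suppose that the open ball of radius $R\ge1$ about $p=q(z_0)$ misses $EA$. Let $\chi$ be a smooth function compactly supported in this ball, equal to $1$ on $B(p,R/2)$, with $|d\chi|\le c$. Let $\psi$ be a fixed bump form on $\R^k$ of integral $1$, translated so as to be supported in $B(z_0,1)$. Put $\Omega=\chi\,g^*\psi$. Then $I_\infty(\Omega)=0$ and $|d\Omega|\le c$.

Let $t=\epsilon R$. The map $g\circ r_t\circ q$ moves points by at most $c(1+\epsilon R)$, so it is proper of degree one. The preimage of $\mathrm{supp}\,\psi$ under this map is sent by $r_t\circ q$ into $B(p,c(1+\epsilon R))$. Fix $\epsilon>0$ with $c\epsilon<1/4$. For large $R$, the function $\chi$ equals $1$ on that ball, and so $I(r_t^*\Omega)=1$. Now \eqref{eq:limit} gives $1\le c\,e^{-\epsilon R}R^k$, which bounds $R$. This proves (i), and shows that $E\neq\emptyset$.

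For (ii), let $x\in E$. Take $\Omega$ with $I_\infty(\Omega)\ne0$, supported in a small ball about $x$ which meets no other flat of $EA$. For all large $t$ we have $I(r_t^*\Omega)\neq0$. Hence $q(\R^k)$ contains a point $x_ta_t\exp(-tH)$ with $x_ta_t\in\mathrm{supp}\,\Omega$. By (i), this point is within $D$ of a flat $x'A$ with $x'\in E$. By \eqref{eq:dist}, $(x'^{-1}x_t)^{-tH}$ is bounded, so $x_t$ is exponentially close to $x'$. This forces $x'=x$ for large $t$. The point is then at bounded distance from $x\exp(-tH)$.
\end{proof}

\section{The complex at infinity}\label{sec:complex}

\subsection{Definition of the complex}
A \emph{face} is a maximal subset of $\fa$ on which each root has constant sign ($+$, $-$ or $0$). The faces form a finite poset $\Sigma$, where $\sigma\le\tau$ means $\sigma\subset\overline\tau$. The least face is $\fa_0=\bigcap\ker\alpha$, and we call it \emph{trivial}. Faces of dimension $k$ and $k-1$ are \emph{chambers} and \emph{panels}. The chamber containing $H$ is $C_0$.

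For a face $\tau$, let $N_\tau$ be the subgroup whose Lie algebra is the sum of the $\fn_\alpha$ with $\alpha\ge0$ on $\tau$. Let $N^\tau$ be the subgroup defined in the same way by the roots vanishing on $\tau$. The faces of $\Delta$ are the symbols $x\tau$, with $x\in N$ and $\tau\in\Sigma$, subject to
$$x\tau=x'\tau'\iff\tau=\tau'\ \text{ and }\ x^{-1}x'\in N_\tau .$$
They are ordered by $x\sigma\le x\tau$ for $\sigma\le\tau$. The group $S$ acts on $\Delta$, with $a\in A$ sending $x\tau$ to $(axa^{-1})\tau$. Each $x\Sigma$ is a copy of $\Sigma$. The faces common to all the $x\Sigma$ are exactly the faces of $C_0$. Note also that $N_{-C_0}=\{e\}$.

\subsection{The action of quasi-isometries}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$, and form the asymptotic cone of $S$ with base point $e$ and scales $n$. Let $\cT$ be the subset of points $[x,a]$ represented by the sequences $x\exp(na)$, with $x\in N$ and $a\in\fa$. By \eqref{eq:dist}, up to multiplicative constants,
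\begin{equation}\label{eq:cone}
d([x,a],[x',a'])\asymp|a-a'|+\max\big(0,\ \max_\alpha-\alpha(a)\big),
\end{equation}
where $\alpha$ runs over the roots for which $\log(x^{-1}x')$ has a non-zero component in $\fn_\alpha$. So $\cT$ is the disjoint union of the cells $\{[x,a]:a\in\tau\}$, indexed by the faces $x\tau$ of $\Delta$. The order of $\Delta$ corresponds to inclusion of closures.

\begin{prop}\label{prop:action}
Each quasi-isometry $f$ of $S$ induces an automorphism $f_*$ of $\Delta$. We have $(fg)_*=f_*g_*$, maps at bounded distance induce the same automorphism, and left translations induce the given action of $S$. Further, put
$$E(f,x)=\{y\in N: y(-C_0)\in f_*(x\Sigma)\}.$$
If $f$ is an $L$-quasi-isometry, then $E(f,x)$ is the set which Theorem \ref{thm:flats} attaches to $f|_{xA}$.
\end{prop}

\begin{proof}
The map $f$ induces a homeomorphism of the asymptotic cone. By Theorem \ref{thm:flats}, it sends $\cT$ into $\cT$. The same holds for a quasi-inverse, so we obtain a homeomorphism of $\cT$. We show that every homeomorphism of $\cT$ permutes the cells.

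Let $\cT_j$ be the union of the cells of dimension at most $j$. By \eqref{eq:cone}, a point of the cell $x\tau$ has a neighborhood which meets only cells $\ge x\tau$. Hence the $j$-cells are open in $\cT_j$, and they are the components of $\cT_j\setminus\cT_{j-1}$.

Let $j>\dim\fa_0$ and let $\tau\in\Sigma$ have dimension $j-1$. Choose a $j$-face above $\tau$, and a root $\alpha$ which vanishes on $\tau$ but not on that face. The span of that face contains two $j$-faces above $\tau$, and $\alpha$ is negative on one of them, say $\sigma$. For $0\ne Y\in\fn_\alpha$, the faces $\exp(tY)\sigma$ are distinct and all lie above $\tau$. So at least three $j$-cells meet along each $(j-1)$-cell. By invariance of domain, $\cT_j$ is not locally homeomorphic to $\R^j$ at any point of a $(j-1)$-cell, nor at any limit of such points. Thus $\cT_{j-1}$ is precisely the non-manifold locus of $\cT_j$. By descending induction, homeomorphisms preserve each $\cT_j$ and permute the cells. This defines $f_*$, and its formal properties are clear.

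Let $E$ be the set attached to $f|_{xA}$. Part (i) of Theorem \ref{thm:flats} gives
\begin{equation}\label{eq:inE}
f_*(x\Sigma)\subset\bigcup_{y\in E}y\Sigma ,
\end{equation}
so $E(f,x)\subset E$. Part (ii) gives the reverse inclusion.
\end{proof}

We write $\cG$ for the group of all the automorphisms $f_*$.

\subsection{Galleries}
Two chambers are adjacent if they share a panel. This defines galleries, and a distance between chambers. In $\Sigma$, the distance is the number of separating root hyperplanes. Let $\ell(C)$ be the distance from $C_0$ to $C\in\Sigma$.

\begin{lemma}\label{lem:gallery}
\begin{enumerate}
\item Let $\pi\in\Sigma$ be a panel and $C^\pm$ the chambers on its two sides, with $C^+$ on the side of $C_0$. The chambers of $\Delta$ containing $x\pi$ are $xC^+$ and the $xyC^-$, $y\in N^\pi$. These are all distinct.
\item Distances within $x\Sigma$ agree with distances in $\Delta$. Each panel of $\Delta$ lies in a unique chamber nearest to $C_0$, and its stabilizer in $N$ is transitive on the other chambers containing it.
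\item If $g$ is an automorphism of $\Delta$ and $C_0\in g\Sigma$, then $g\Sigma=x\Sigma$ for some $x\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The roots vanishing on $\pi$ are proportional and positive on $H$, so they are positive on $C^+$ and negative on $C^-$. Hence $N_{C^+}=N_\pi=N^\pi\ltimes N_{C^-}$, which gives (i).

The map $x\tau\mapsto\tau$ does not increase distances, and it is an isomorphism on each $x\Sigma$. So distances within $x\Sigma$ are as claimed. Since $C_0\in x\Sigma$, the distance from $C_0$ to $xC$ is $\ell(C)$. Now (ii) follows from (i).

It also follows that a minimal gallery from $C_0$ to $xC$ lies in $x\Sigma$. Indeed, traversed backwards, it passes at each step to the chamber of a panel which is nearest to $C_0$. For (iii), let $C=g^{-1}C_0$. The distance from $C$ to $-C$ is the total number of hyperplanes, so $g(-C)=x(-C_0)$ for some $x$. Every chamber of $\Sigma$ lies on a minimal gallery from $C$ to $-C$. Hence $g\Sigma\subset x\Sigma$, and equality holds by counting.
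\end{proof}

\subsection{Reflections}
Let $\pi_1,\dots,\pi_r$ be the panels of $C_0$, and let $\alpha_i$ be a root vanishing on $\pi_i$. Let $C_i\in\Sigma$ be the chamber across $\pi_i$. We call $i$ \emph{mobile} if the orbit $\cG C_0$ contains a second chamber through $\pi_i$. By Lemma \ref{lem:gallery}, it then contains all the chambers through $\pi_i$. Let $J$ be the set of mobile indices.

\begin{lemma}\label{lem:reflection}
For $j\in J$ there is an $s_j\in\cG$ which preserves $\Sigma$, exchanges $C_0$ and $C_j$, and fixes all faces of $\pi_j$. The group $\cG$ is generated by the $s_j$ and the stabilizer of $C_0$.
\end{lemma}

\begin{proof}
Let $P\subset\cG$ be the subgroup fixing all faces of $\pi_j$. It contains $N^{\pi_j}$, which fixes $C_0$ and is transitive on the other chambers through $\pi_j$. Write $C_j=gC_0$ with $g\in\cG$. Then $g^{-1}\pi_j$ is a panel $\pi_i$ of $C_0$. The group $gN^{\pi_i}g^{-1}$ lies in $P$, fixes $C_j$, and is transitive on the other chambers through $\pi_j$. So $P$ is doubly transitive on these chambers, and some $p\in P$ exchanges $C_0$ and $C_j$. By Lemma \ref{lem:gallery}, $p\Sigma=x\Sigma$ for some $x\in N$. This set contains $C_j$, so $xC_j=C_j$. Take $s_j=x^{-1}p$.

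Now let $g\in\cG$ with $gC_0\ne C_0$. Take a minimal gallery from $C_0$ to $gC_0$. Its second chamber is $yC_i$, for some $i$ and some $y\in N$. Among the chambers through $\pi_i$, the chamber $C_0$ is not the nearest to $gC_0$. By Lemma \ref{lem:gallery}(ii), transported by $g$, an element of $gNg^{-1}$ moves $C_0$ to another chamber through $\pi_i$. Hence $i\in J$. The chamber $(ys_i)^{-1}gC_0$ is closer to $C_0$ than $gC_0$ is, and we finish by induction.
\end{proof}

\begin{lemma}\label{lem:signs}
For each $J'\subset J$, there is a chamber of $\Sigma$ on which $\alpha_j<0$ for $j\in J'$ and $\alpha_l>0$ for $l\notin J'$.
\end{lemma}

\begin{proof}
Fix $j\in J$ and put $s=s_j$. The half-space bounded by a panel consists of the chambers nearer to one side of the panel than to the other. So $s$ permutes the half-spaces defined by roots, and it preserves the hyperplane $\ker\alpha_j$. It fixes a maximal chain of faces of this hyperplane. Any two maximal chains are joined by a sequence of steps, each replacing one face by the unique alternative. Hence $s$ fixes every face in $\ker\alpha_j$.

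Let $l\ne j$, and write $s\{\alpha_l>0\}=\{\beta>0\}$. Then $\beta$ vanishes on $\ker\alpha_j\cap\ker\alpha_l$, so $\beta=\lambda\alpha_l+\mu\alpha_j$. Since $\beta>0$ on $s\pi_j=\pi_j$, we have $\lambda>0$. Since $\beta>0$ on $sC_j=C_0$, we have $\beta\ge0$ on $\pi_l$, and so $\mu\ge0$. Therefore
$$s^{-1}\big(\{\alpha_l>0\}\cap\{\alpha_j>0\}\big)\subset\{\alpha_l>0\}.$$

Among the chambers on which $\alpha_l>0$ for all $l\notin J'$, choose $C$ with $\ell(C)$ maximal. Suppose that $\alpha_j>0$ on $C$ for some $j\in J'$. Then $s_j^{-1}C$ is another such chamber. Its distance from $C_0$ equals the distance from $C_j$ to $C$, which is $\ell(C)+1$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:alternative}
If some index is not mobile, then $\cG$ fixes a non-trivial face of $C_0$. If all indices are mobile, then $\alpha_1,\dots,\alpha_r$ are linearly independent, and the group generated by $N$ and the $s_j$ is transitive on the chambers of $\Delta$.
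\end{prop}

\begin{proof}
By Lemma \ref{lem:signs}, the image of the convex set $\{\alpha_l>0:l\notin J\}$ under $(\alpha_j)_{j\in J}$ meets every open orthant of $\R^J$. Hence it contains $0$, and the $\alpha_j$, $j\in J$, are independent. So the set
$$\tau=\{a:\alpha_j(a)=0\text{ for }j\in J,\ \alpha_l(a)>0\text{ for }l\notin J\}$$
is non-empty. It is the largest face of $C_0$ lying in all the mobile panels. The stabilizer of $C_0$ permutes these panels and so fixes $\tau$, and each $s_j$ fixes $\tau$. By Lemma \ref{lem:reflection}, $\cG$ fixes $\tau$. If some index is not mobile, $\tau$ is non-trivial.

If all indices are mobile, the orbit of $C_0$ under $\langle N,s_1,\dots,s_r\rangle$ contains all chambers adjacent to $C_0$. By connectedness it contains all chambers.
\end{proof}

\section{Proof of Theorem \ref{thm:dichotomy}}\label{sec:building}

By Proposition \ref{prop:alternative}, we may assume in this section that all indices are mobile. We must show that $S$ is a product as in (ii).

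\subsection*{Step 1}
First we show that $\Delta$ is a building. Modulo $\fa_0$, the chamber $C_0$ is a simplicial cone, so every chamber is one. We regard the trivial face as the empty simplex, and call the faces just above it vertices. As $N_\tau$ is the intersection of the groups $N_v$ over the vertices $v$ of $\tau$, a face of $\Delta$ is determined by its vertices. So $\Delta$ is a simplicial chamber complex, and it is thick by Lemma \ref{lem:gallery}(i).

Take the thin complexes $g\Sigma$, $g\in\cG$, as apartments. Any two chambers lie in an apartment, since one of them can be moved to $C_0$. Suppose two apartments share a chamber. After moving it to $C_0$, they are $x\Sigma$ and $x'\Sigma$, by Lemma \ref{lem:gallery}(iii). Then $x'x^{-1}$ is an isomorphism between them which fixes their intersection. For two apartments sharing two arbitrary simplices, we compare each with an apartment containing a chamber of the first through one simplex and a chamber of the second through the other. These are the axioms of \cite[3.1]{Tits}, so $\Delta$ is a spherical building.

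The type-preserving subgroup $\cG^\circ$ of $\cG$ contains $S$ and the $s_j$, so it is transitive on chambers. The walls of the Coxeter complex $\Sigma$ are the root hyperplanes, and opposition in $\Sigma$ is $\tau\mapsto-\tau$.

\begin{lemma}\label{lem:moufang}
For each half-apartment, $\cG^\circ$ has a subgroup which fixes all chambers having a panel in its interior, and which is transitive on the apartments containing it.
\end{lemma}

\begin{proof}
Using $\cG^\circ$, we may assume the half-apartment lies in $\Sigma$ and contains $C_0$. It is then $\{\alpha\ge0\}$ for a root $\alpha$. Let $U$ be the subgroup defined by the roots proportional to $\alpha$. If $\pi$ is a panel on which $\alpha>0$, then $U\subset N_{C^-}\subset N_{C^+}$, in the notation of Lemma \ref{lem:gallery}. As $N^\pi$ normalizes $N_{C^-}$, the group $U$ fixes every chamber through $\pi$.

An apartment containing $\{\alpha\ge0\}$ has the form $x\Sigma$, where $x\in N_C$ for all chambers $C$ on which $\alpha>0$. Every root not proportional to $\alpha$ is negative on one of these chambers. Hence $x\in U$.
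\end{proof}

\subsection*{Step 2}
Next we define a topology on $\Delta$. The key point is that fixing a vertex is a closed condition.

\begin{lemma}\label{lem:closed}
Let $v,v'$ be vertices of $C_0$, and let $f_n\to f$ in $\cQ_L$. If $(f_n)_*v=v'$ for all $n$, then $f_*v=v'$.
\end{lemma}

\begin{proof}
Put $M=N^{v'}=N_{-v'}$, and fix $x\in N$. The apartment $(f_n)_*(x\Sigma)$ contains $v'$, so it has exactly one vertex opposite to $v'$. For $y\in E(f_n,x)$, the vertex $y(-v')$ lies in this apartment and is opposite to $v'$. Hence $E(f_n,x)$ lies in a single coset $y_nM$. By Theorem \ref{thm:flats}, $f_n(xA)$ lies within $D$ of $y_nMA$.

As $f_n(x)$ is bounded, we can choose the $y_n$ bounded. Passing to a limit, $f(xA)$ lies within $D$ of $yMA$ for some $y\in N$. Let $y'\in E(f,x)$. The ray $y'\exp(-tH)$ stays at bounded distance from $yMA$. By \eqref{eq:dist}, $y'$ is a limit of points of $yM$. Thus $E(f,x)\subset yM$.

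The set $E(f,x)$ is non-empty, so the apartment $f_*(x\Sigma)$ contains the vertex $y(-v')$. It also contains a vertex opposite to $y(-v')$. By \eqref{eq:inE}, this vertex lies in an apartment $ym\Sigma$ with $m\in M$. In that apartment, the vertex opposite to $y(-v')$ is $v'$. We conclude that $f_*^{-1}v'\in x\Sigma$. As $x$ is arbitrary, $f_*^{-1}v'$ is a vertex of $C_0$.

Now apply the same argument to $f_n\circ g$, where $g$ is any quasi-isometry with $g_*v=v$. It shows that $f_*^{-1}v'$ is a vertex of $g_*C_0$. Every chamber through $v$ arises in this way. By thickness, the only vertex common to all these chambers is $v$.
\end{proof}

Let $V$ be the vertex set of $\Delta$ and $V_0$ that of $C_0$. For large $L$, every chamber has the form $f_*C_0$ with $f\in\cQ_L$. To see this, choose for each of the finitely many chambers $C\in\Sigma$ a quasi-isometry $w_C$ taking $C_0$ to $C$. The map $p\mapsto x\,w_C(sp)$ takes $C_0$ to $xC$, and for a suitable $s\in S$ it moves $e$ a bounded distance.

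Give $V$ the quotient topology defined by the surjection
$$\cQ_L\times V_0\to V,\qquad (f,v)\mapsto f_*v .$$
The corresponding equivalence relation is closed. Indeed, let $(f_n)_*v=(f'_n)_*v'$ with $f_n\to f$ and $f_n'\to f'$. After passing to a subsequence, quasi-inverses $\bar f'_n$ of the $f'_n$ converge to a quasi-inverse of $f'$. Lemma \ref{lem:closed}, applied to $\bar f'_n\circ f_n$, gives $f_*v=f'_*v'$.

So $V$ is compact and metrizable. The topology does not depend on $L$, since a continuous bijection of compact Hausdorff spaces is a homeomorphism. Composition of maps is continuous, and therefore
\begin{equation}\label{eq:cont}
\cQ_L\times V\to V,\quad(f,v)\mapsto f_*v,\quad\text{is continuous for every }L.
\end{equation}
In particular, $\cG$ acts by homeomorphisms and the action of $S$ is continuous.

\begin{lemma}\label{lem:compact}
With this topology, $\Delta$ is a compact metric building, and its space of chambers is a manifold.
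\end{lemma}

\begin{proof}
Let $X\subset V^r$ be the set of all orderings of the vertex sets of chambers. It is compact, being the union of finitely many continuous images of $\cQ_L$. According to the order of the types, it is the disjoint union of $r!$ orbits $X_\sigma$ of $\cG^\circ$. These are permuted transitively by permutations of the coordinates.

Each $X_\sigma$ is a finite union of $N$-orbits. Each of these orbits is a continuous injective image of a Euclidean space $N/N_C$. By Baire's theorem, the image of some closed ball has an interior point in $X$. So some non-empty open subset of $X$ lies in one $X_\sigma$ and is homeomorphic to an open subset of a Euclidean space. By homogeneity, every $X_\sigma$ is a manifold and is open in $X$. Hence every $X_\sigma$ is compact. The simplices of a given type form a projection of some $X_\sigma$, so they too form a compact set.
\end{proof}

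\subsection*{Step 3}
Now we identify the factors of rank at least two. Write $\Delta=\Delta_1*\dots*\Delta_p$ as a join of irreducible buildings, and accordingly $\Sigma=\Sigma_1*\dots*\Sigma_p$. Choose a vector in each vertex of $C_0$, and let $\fa_i$ be the span of those belonging to $\Sigma_i$. Then $\fa=\fa_0\oplus\fa_1\oplus\dots\oplus\fa_p$.

A wall of a join contains all the factors but one. Hence each root is non-zero on exactly one $\fa_i$. Let $\fn_i$ be the sum of the corresponding spaces $\fn_\alpha$. The sum of two roots belonging to different indices is not a root, so $N=N_1\times\dots\times N_p$. The group $N_i$ is simply-transitive on the chambers of $\Delta_i$ opposite to $C_0\cap\Delta_i$, and the other $N_j$ act trivially on $\Delta_i$. It remains to understand the action of $A$ on $N_i$.

\begin{lemma}\label{lem:higher}
If $\dim\fa_i\ge2$, then $\fa_j$ centralizes $\fn_i$ for all $j\neq i$, including $j=0$. Moreover, $N_iA_i$ is an Iwasawa subgroup of a simple Lie group of real rank $\dim\fa_i$.
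\end{lemma}

\begin{proof}
By Lemmas \ref{lem:moufang} and \ref{lem:compact}, Theorem \ref{thm:BS} applies to $\Delta_i$. Let $G$ be the resulting simple group; its real rank is $\dim\fa_i$. The action of $S$ gives a continuous homomorphism $S\to G$. Its image lies in the minimal parabolic subgroup $M'A'N'$ fixing $C_0\cap\Delta_i$. We may assume that $M'A'$ is the subgroup fixing $\Sigma_i$, so that it contains the image of $A$.

A connected solvable subgroup of $M'\times A'$ is abelian, because $M'$ is compact. Hence $N=[S,S]$ maps into $N'$. Both $N_i$ and $N'$ are simply-transitive on the opposite chambers, so $N_i\to N'$ is an isomorphism.

Let $a\in A$ map to $m'a'$. The eigenvalues of $\Ad(a)$ on $\fn_i$ are positive, so $\Ad(m')$ is trivial on $\fn'$. Thus $A$ acts on $\fn_i\simeq\fn'$ through $A'$, and in particular diagonalizably. For $j\neq i$, the roots of $\fn_i$ vanish on $\fa_j$, so $\fa_j$ acts trivially. Finally, $\fa_i\to\fa'$ is injective, and the dimensions agree.
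\end{proof}

\subsection*{Step 4}
Finally, we show that the factors of rank one split off.

\begin{lemma}\label{lem:one}
If $\dim\fa_i=1$, then $\fa_j$ centralizes $\fn_i$ for all $j\ne i$, including $j=0$.
\end{lemma}

\begin{proof}
Here $\Delta_i$ is a compact set of vertices. One of them, which we call $\infty$, belongs to $C_0$. The others form a free $N_i$-orbit, which we identify with $N_i$ so that $\Sigma_i=\{e,\infty\}$. By Baire's theorem this identification is a homeomorphism, so $\Delta_i$ is the one-point compactification of $N_i$. An element $a^{-1}\in A$ acts by $y\mapsto y^a$.

Let $w$ be a quasi-isometry inducing the reflection which exchanges $e$ and $\infty$. It restricts to a homeomorphism $w_*$ of $N_i\setminus\{e\}$. Since $w_*\Sigma=\Sigma$, the set $w(A)$ lies within some distance $D$ of $A$.

Suppose that $b\in\fa_j$ acts non-trivially on $\fn_i$. It acts nilpotently. Put $a_n=nb+\epsilon(\log n)H$, with $\epsilon>0$ small. If $y\in N_i$ commutes with $b$, then $y^{a_n}\to e$. Otherwise $\|y^{nb}\|$ grows at least linearly in $n$, and $y^{a_n}\to\infty$.

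Choose $a_n'\in A$ within distance $D$ of $w(a_n)$. The maps $g_n(s)=(a'_n)^{-1}w(a_ns)$ lie in some $\cQ_L$, and we may assume that they converge. Each $(g_n)_*$ exchanges $e$ and $\infty$, and
$$(g_n)_*(y^{a_n})=(w_*y)^{a_n'} .$$
By \eqref{eq:cont}, $(w_*y)^{a'_n}\to e$ whenever $y$ does not commute with $b$. These $w_*y$ form a non-empty open subset of $N_i$, so the linear maps $e^{-\ad a_n'}$ tend to $0$ on $\fn_i$. On the other hand, some $y\neq e$ commutes with $b$, and for this $y$ we get $(w_*y)^{a'_n}\to\infty$. This is a contradiction.
\end{proof}

By Lemmas \ref{lem:higher} and \ref{lem:one}, $S=A_0\times N_1A_1\times\dots\times N_pA_p$. Each $N_iA_i$ is an Iwasawa group of higher rank or a Heintze group. This proves Theorem \ref{thm:dichotomy}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\Lambda$ be a unimodular, compactly generated, locally compact group with a word metric, and let $u:\Lambda\to S$ be a quasi-isometry. For some $L$, there are $L$-quasi-isometries $f_\gamma$ of $S$, $\gamma\in\Lambda$, such that $d(f_\gamma(u(\lambda)),u(\gamma\lambda))\le L$ for all $\lambda\in\Lambda$. In this section the constants $c$ may also depend on $\Lambda$, $u$ and the vector $b$ below, but not on $\epsilon$.

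\subsection{An obstruction to unimodularity}

\begin{defin}
A family of $L$-quasi-isometries of $S$ is ascending along $b\in\fa$ if, for each $\epsilon>0$, there is a constant $c_\epsilon$ such that
$$\alpha\big(h(f(s\exp tb))-h(f(s))\big)\ge-\epsilon t-c_\epsilon$$
for all $f$ in the family, all roots $\alpha$, all $s\in S$ and all $t\ge0$.
\end{defin}

\begin{prop}\label{prop:transport}
If $\tr\ad b>0$, then the family $\{f_\gamma\}$ is not ascending along $b$.
\end{prop}

\begin{proof}
Suppose that it is. Fix $\epsilon>0$, and let $T$ be a large integer. For $f=f_\gamma$ and $s\in S$, put $p_j=f(s\exp jb)$. Write $p_{j-1}^{-1}p_j=a_jy_j$, where $a_j\in A$ and $y_j\in N$ are bounded. Then
$$p_0^{-1}p_T=a\,y_1^{b_1}\cdots y_T^{b_T},\qquad a=h(p_T)-h(p_0),\quad b_j=h(p_T)-h(p_j).$$
We have $|b_j|\le cT$, and $\alpha(b_j)\ge-\epsilon T-c_\epsilon$ for all roots. So $\|y_j^{b_j}\|\le e^{2\epsilon T}$ for large $T$. As $N$ is nilpotent, the product of these $T$ elements has norm at most $e^{c\epsilon T}$. By \eqref{eq:dist},
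\begin{equation}\label{eq:thin}
f(s)^{-1}f(s\exp Tb)\ \text{ lies within distance $c\epsilon T$ of }\ \{a\in A:|a|\le cT\}.
\end{equation}

Put $o=u(1)$ and $P=B(o,1)\exp(-Tb)$. The volume of $P$ is $e^{\kappa T}\vol B(o,1)$, where $\kappa=\tr\ad b$. Choose a maximal, widely separated subset of $P$. For each of its points $s$, choose $\gamma_s\in\Lambda$ with $u(\gamma_s)$ within $c$ of $s$. Let $\Lambda_T$ be the union of the disjoint sets $\gamma_sK$, where $K$ is a fixed compact neighborhood of $1$. The Haar measure of $\Lambda_T$ is at least $e^{\kappa T}/c$.

Let $\gamma\in\gamma_sK$ and $f=f_{\gamma^{-1}}$. Then $f(s)$ is within $c$ of $o$. Since $s\exp Tb\in B(o,1)$, the point $f(s\exp Tb)$ is within $c$ of $u(\gamma^{-1})$. By \eqref{eq:thin}, $u(\gamma^{-1})$ lies within $c\epsilon T$ of a set $p\{a:|a|\le cT\}$, where $p=f(s)\in B(o,c)$.

For a given $p$, this region is covered by at most $cT^ke^{c\epsilon T}$ unit balls. By \eqref{eq:dist}, we must still control the dependence on $p$. For this we choose the quasi-isometries and the points more carefully. Replacing $f$ by a map at bounded distance does not affect the ascending property or \eqref{eq:thin}, apart from constants. So, for each $\gamma$ separately, we may modify $f$ on a ball of bounded radius about $s$ to arrange that $f(s)=o$. Then $p=o$ for all $\gamma\in\Lambda_T$.

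Hence $u(\Lambda_T^{-1})$ is covered by $cT^ke^{c\epsilon T}$ unit balls, and $\Lambda_T^{-1}$ has Haar measure at most $cT^ke^{c\epsilon T}$. By unimodularity, $\Lambda_T$ and $\Lambda_T^{-1}$ have the same measure. Choosing $\epsilon$ with $c\epsilon<\kappa$ and letting $T\to\infty$, we get a contradiction.
\end{proof}

\begin{lemma}\label{lem:ascending}
Suppose that $\cG$ fixes a face $\tau$ of $C_0$, and let $b\in\tau$. For each $L$, the family of all $L$-quasi-isometries is ascending along $b$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$, and let $f$ be an $L$-quasi-isometry with $f(e)=e$. As $f_*\tau=\tau$, the $\omega$-limit of $h(f(\exp nb))/n$ lies in $\tau$, where all roots are non-negative. So there is an $n\ge1$ with
$$\alpha\big(h(f(\exp nb))\big)>-\epsilon n\qquad\text{for all roots }\alpha .$$
This is an open condition on $f$. By compactness, $n$ can always be chosen below some bound $n_0$.

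For a general $f$ and $s\in S$, apply this to the map $p\mapsto f(s)^{-1}f(sp)$. Then repeat with $s\exp nb$ in place of $s$, and so on. This divides $[0,t]$ into steps on which the inequality holds, and a last piece of length at most $n_0$. Adding up gives the claim, with $c_\epsilon=cn_0$.
\end{proof}

\subsection{The completely solvable case}\label{sec:cs}

\begin{prop}\label{prop:cs}
If $S$ is quasi-isometric to $\Lambda$, then $S$ is the product of some $\R^m$ and an Iwasawa group.
\end{prop}

\begin{proof}
If $b$ lies in a non-trivial face of $C_0$, then $\tr\ad b>0$. So Lemma \ref{lem:ascending} and Proposition \ref{prop:transport} exclude case (i) of Theorem \ref{thm:dichotomy}. Hence $S=\R^m\times S_1\times\dots\times S_p$, as in case (ii). Suppose that $S_1$ is a Heintze group which is not an Iwasawa group. In particular, $\dim N_1\ge2$.

By Theorem \ref{thm:KKL}, $\Lambda$ permutes the factors $S_i$. For $\gamma$ near $1$, the map $f_\gamma$ moves the points of an arbitrarily large ball by at most $c$, so its permutation is trivial. After passing to an open subgroup of finite index, we may therefore assume that $\Lambda$ preserves each factor. It then has a cobounded quasi-action on $S_1$.

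Let $b\in\fa_1$ be a vector on which the roots of $\fn_1$ are positive. The $S_i$-coordinate of $f_\gamma(s\exp tb)$, for $i\ne1$, varies by a bounded amount as $t$ varies. So the inequality defining an ascending family holds for the roots of all the other factors. We show that it can be arranged for the roots of $\fn_1$ as well. This contradicts Proposition \ref{prop:transport}.

Suppose first that $S_1$ is not of Carnot type. By Theorem \ref{thm:rank1}(i), the quasi-action fixes $\infty$. By the stability of quasi-geodesics, the image of a ray $s\exp tb$ in $S_1$ is uniformly close to another such ray. Along it, the height can decrease only by a bounded amount, as required.

Now suppose that $S_1$ is of Carnot type. Compose $u$ with a quasi-isometry of the factor $S_1$ given by Theorem \ref{thm:rank1}(ii). We may then assume that the quasi-action on $S_1$ is at bounded distance from an action by isometries of a left-invariant metric. The isometry group of this metric is $S_1K$, where $K$ is the compact stabilizer of $e$. By Theorem \ref{thm:jab}, it is not unimodular. The logarithm $\chi$ of its modular function vanishes on $K$ and on $N_1$. So $\chi|_{S_1}$ is a non-zero multiple of the height. For an isometry $\varphi$ and $s\in S_1$, we have $\varphi\circ s\in\varphi(s)K$, whence $\chi(\varphi(s))=\chi(\varphi)+\chi(s)$. Thus isometries preserve differences of heights, and again the inequality holds.
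\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Denote the given group by $R$. It is contractible, so a symmetric metric on $R$ has no compact factor. Hence (iv) implies (i), by \cite{Borel}. The \v Svarc--Milnor lemma shows that (i) implies (ii), and (iii) follows since discrete groups are unimodular.

Assume (iii), and take $S$ and $T$ as in Lemma \ref{lem:shadow}. Then $S$ is quasi-isometric to $R$. By Proposition \ref{prop:cs}, $S=\R^m\times S'$ with $S'$ an Iwasawa group; this is trivially true if $S$ is abelian. The proof gives $\R^m=A_0$ and $N\subset S'$, so $T$ preserves both factors and fixes the first.

The group $S'$ carries a symmetric Einstein metric. Apply Theorem \ref{thm:GJ} to any $T$-invariant left-invariant metric on $S'$. It shows that $T$ preserves a symmetric left-invariant metric on $S'$, and so one on $S$. The group $R$ acts simply-transitively by isometries of this metric, which proves (iv).

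If $R$ is completely solvable, then $R=S$. This gives the last assertion.
\end{proof}

\section{Applications to Einstein and non-positively curved spaces}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:einstein}]
By \cite{BL}, the manifold $M$ is isometric to a simply-connected solvable Lie group $S$ with a left-invariant metric. By \cite{Lauret,Heber}, the group $S$ can be chosen completely solvable and positive, and its left-invariant Einstein metric is unique up to isometry and scaling.

Suppose that $M$ is quasi-isometric to a finitely generated group. A positive group has trivial center, so Theorem \ref{thm:main} shows that $S$ is an Iwasawa group. It therefore has a symmetric Einstein metric, and by uniqueness $M$ is symmetric. The converse follows from \cite{Borel}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hadamard}]
Write $M=\R^m\times M_0$, where $M_0$ has no Euclidean de Rham factor. By \cite{AW1,AW2}, $M_0$ has a simply-transitive solvable group of isometries $S_0$, with an element $H$ whose eigenvalues on $[\fs_0,\fs_0]$ have positive real part. Thus $\R^m\times S_0$ is weakly positive and acts simply-transitively on $M$. If $M$ is quasi-isometric to a finitely generated group, this group preserves a symmetric metric, by Theorem \ref{thm:main}.

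Two metrics invariant under the same transitive group are bi-Lipschitz. This gives the last assertion and, with \cite{Borel}, the converse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
By Theorem \ref{thm:main}, $\Gamma$ is quasi-isometric to $\R^m\times X$, where $X$ is a point or a symmetric space of non-compact type. By the main theorem of \cite{KL01}, $\Gamma$ has a finitely generated normal subgroup quasi-isometric to $\R^m$, whose quotient is a cocompact lattice in the isometry group of $X$, after rescaling the factors of $X$. A finitely generated group quasi-isometric to $\R^m$ is virtually $\mathbb Z^m$.
\end{proof}

\begin{thebibliography}{GSWW26}

\bibitem[AC99]{AC} D.~V. Alekseevsky and V.~Cort\'es, \emph{Isometry groups of homogeneous quaternionic K\"ahler manifolds}, J. Geom. Anal. \textbf{9} (1999), 513--545.

\bibitem[AW76a]{AW1} R.~Azencott and E.~N. Wilson, \emph{Homogeneous manifolds with negative curvature. I}, Trans. Amer. Math. Soc. \textbf{215} (1976), 323--362.

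\bibitem[AW76b]{AW2} R.~Azencott and E.~N. Wilson, \emph{Homogeneous manifolds with negative curvature. II}, Mem. Amer. Math. Soc. \textbf{8} (1976), no.~178.

\bibitem[BLPS99]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999), 29--66.

\bibitem[BL23]{BL} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), 591--651.

\bibitem[Bor63]{Borel} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem[BS87]{BS} K.~Burns and R.~Spatzier, \emph{On topological Tits buildings and their classification}, Publ. Math. IH\'ES \textbf{65} (1987), 5--34.

\bibitem[CCMT15]{CCMT} P.-E. Caprace, Y.~Cornulier, N.~Monod, and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947.

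\bibitem[CP17]{CP} M.~Carrasco Piaggio, \emph{Orlicz spaces and the large scale geometry of Heintze groups}, Math. Ann. \textbf{368} (2017), 433--481.

\bibitem[Cor18]{Cornulier} Y.~Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, New directions in locally compact groups, London Math. Soc. Lecture Note Ser. \textbf{447}, 2018, 275--342.

\bibitem[DFX23]{DFX} T.~Dymarz, D.~Fisher, and X.~Xie, \emph{A fibered Tukia theorem for nilpotent Lie groups}, Ann. Fenn. Math. \textbf{48} (2023), 653--680.

\bibitem[EF97]{EF} A.~Eskin and B.~Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. \textbf{10} (1997), 653--692.

\bibitem[EFW12]{EFW} A.~Eskin, D.~Fisher, and K.~Whyte, \emph{Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs}, Ann. of Math. \textbf{176} (2012), 221--260.

\bibitem[GJ19]{GJ} C.~S. Gordon and M.~Jablonski, \emph{Einstein solvmanifolds have maximal symmetry}, J. Differential Geom. \textbf{111} (2019), 1--38.

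\bibitem[GW88]{GW} C.~S. Gordon and E.~N. Wilson, \emph{Isometry groups of Riemannian solvmanifolds}, Trans. Amer. Math. Soc. \textbf{307} (1988), 245--269.

\bibitem[GP24]{GP} I.~Grayevsky and G.~Pallier, \emph{Sublinear bilipschitz equivalence and the quasiisometric classification of solvable Lie groups}, arXiv:2410.05042.

\bibitem[GSWW26]{GSWW} D.~Groves, E.~Stark, G.~S. Walsh, and K.~Whyte, \emph{Hyperbolic spaces with geometric and geometrically finite quasi-actions are symmetric}, arXiv:2604.13898.

\bibitem[Han57]{Hano} J.~Hano, \emph{On Kaehlerian homogeneous spaces of unimodular Lie groups}, Amer. J. Math. \textbf{79} (1957), 885--900.

\bibitem[Heb98]{Heber} J.~Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. \textbf{133} (1998), 279--352.

\bibitem[Hei74]{Heintze} E.~Heintze, \emph{Compact quotients of homogeneous negatively curved Riemannian manifolds}, Math. Z. \textbf{140} (1974), 79--80.

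\bibitem[Isl22]{Isl} H.~Isleifsson, \emph{Linear isoperimetric inequality for homogeneous Hadamard manifolds}, arXiv:2203.09166.

\bibitem[Jab15]{Jab} M.~Jablonski, \emph{Strongly solvable spaces}, Duke Math. J. \textbf{164} (2015), 361--402.

\bibitem[KKL98]{KKL} M.~Kapovich, B.~Kleiner, and B.~Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology \textbf{37} (1998), 1193--1211.

\bibitem[KLa20]{KlLa} B.~Kleiner and U.~Lang, \emph{Higher rank hyperbolicity}, Invent. Math. \textbf{221} (2020), 597--664.

\bibitem[KL97]{KL97} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997), 115--197.

\bibitem[KL01]{KL01} B.~Kleiner and B.~Leeb, \emph{Groups quasi-isometric to symmetric spaces}, Comm. Anal. Geom. \textbf{9} (2001), 239--260.

\bibitem[Lau10]{Lauret} J.~Lauret, \emph{Einstein solvmanifolds are standard}, Ann. of Math. \textbf{172} (2010), 1859--1877.

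\bibitem[Mos73]{Mostow} G.~D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies \textbf{78}, Princeton University Press, 1973.

\bibitem[Ope26]{OAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, 2026, github.com/openai/math.

\bibitem[Tit74]{Tits} J.~Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. \textbf{386}, Springer, 1974.

\end{thebibliography}

\end{document}
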